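# Optimal fault-tolerant BFS structures for every constant number of failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $f$, we prove that every unweighted $n$-vertex graph with $\sigma$ sources has a subgraph with $O(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ edges that preserves all distances from the sources after any $f$ failures. The graph may be directed or undirected, and both edges and vertices may fail. This matches Parter's 2015 lower bound up to a constant factor. Tight bounds were previously known only for $f\le2$; for $f\ge3$ the best upper bound was $\tilde O(\sigma^{1/2^f}n^{2-1/2^f})$. We also determine the optimal size for bounded integer weights and obtain sparser fault-tolerant additive spanners.

## 1. Introduction

Let $G=(V,E)$ be a simple directed or undirected graph on $n$ vertices, with integer edge weights in $[1,M]$. The unweighted case is $M=1$. Let $S\subseteq V$ be a set of $\sigma\ge1$ sources, and let $f\ge1$.

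A spanning subgraph $H$ is an **$f$-fault-tolerant $S\times V$ preserver** if
$$\operatorname{dist}_{H-F}(s,v)=\operatorname{dist}_{G-F}(s,v)$$
for every $F\subseteq V\cup E$ with $|F|\le f$, every $s\in S\setminus F$ and every $v\in V\setminus F$. In unweighted graphs, such subgraphs are also called *fault-tolerant BFS structures*. Upper bounds for this definition also apply when only edges, or only vertices, may fail.

### Previous results

For unweighted graphs the following was known.

| Failures | Number of edges | Reference |
|---|---|---|
| $f=1$ | $\Theta(\sigma^{1/2}n^{3/2})$ | Parter and Peleg [10] |
| $f=2$ | $\Theta(\sigma^{1/3}n^{5/3})$ | Parter [9]; Gupta and Khan [5] |
| any fixed $f$ | $\Omega(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ | Parter [9] |
| any fixed $f$ | $\tilde O(\sigma^{1/2^f}n^{2-1/2^f})$ | Bodwin, Grandoni, Parter and Vassilevska Williams [2]; see also [3] |

Parter [9] left the tight bound for general $f$ open. Parter and Petruschka [11] recently settled an analogous question for correlated "color" faults, and describe the gap in the classical model as open.

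### New results

**Theorem 1.** Every inclusion-minimal $f$-fault-tolerant $S\times V$ preserver has at most
$$C_f\,\sigma^{1/(f+1)}M^{f/(f+1)}\,n^{2-1/(f+1)}$$
edges, where $C_f=(f+2)^{O(f)}$. The minimum of this bound and $n^2$ is optimal up to a factor depending only on $f$.

For one source in an unweighted graph, the exponent drops from $15/8$ to the optimal $7/4$ when $f=3$. It drops from $31/16$ to the optimal $9/5$ when $f=4$.

**Theorem 2.** For every integer $R\ge1$, there is a subgraph $H$ with $O_f(\sigma Rn)$ edges that satisfies the preserver condition whenever $\operatorname{dist}_{G-F}(s,v)\le R$.

Suppose all distances from a single source stay at most $D$ under $f$ failures. Theorem 2 then gives $O_f(Dn)$ edges, where the bound in [9] is $O(D^fn)$. (The latter needs the distance assumption only for $f-1$ failures.)

**Corollary 3.** Every undirected unweighted graph has a subgraph with
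$$O_f\big(n^{2-1/(f+2)}\log^{1/(f+2)}n\big)$$
edges that preserves all pairwise distances up to additive error $2$ after any $f$ edge or vertex failures.

For $f\ge3$ this improves the bound $\tilde O_f(n^{2-1/(2^f+1)})$ of [2].

All results are unconditional. A minimal preserver can be found in $n^{O(f)}$ time by deleting unnecessary edges one at a time. We do not optimize this running time or the constant $C_f$.

### Approach

Our approach shares a viewpoint with the hardness results of Henzinger, Lincoln, Neumann and Vassilevska Williams [6] for sensitivity oracles: *a constant number of changes can select one of many prebuilt alternatives.*

Their two-failure reduction uses a path whose exits have decreasing lengths. Cutting the path just after exit $i$ removes the later exits, while the earlier exits lose on length. Exit $i$ is therefore selected. This gadget builds on [12], and versions of it appear in the lower bounds of [9, 10].

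We define a *selector*, of which this gadget is an example, and use it to prove an upper bound. In a minimal preserver, the edges needed to enter any one vertex are the alternatives of a selector (Section 2). We then show that no selector beats nested copies of the path gadget by more than a constant factor, in either of two senses.

* **Length (Section 3).** Selecting among $L$ alternatives from one source requires paths of length $\Omega_f(L)$.
* **Size (Section 4).** In an unweighted graph, it requires $\Omega_f(L^{1+1/f})$ vertices.

The length bound is the main new argument. It combines submodularity with minimum-cost flow duality, and can be viewed as a metric counterpart of the arguments for important separators [7] and fault-tolerant reachability [1]. Counting last edges comes from [10]. Minimal preservers are also used in [4].

## 2. Selectors

Write $|W|$ for the total length of a walk $W$.

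**Definition.** An **$f$-selector** consists of a finite digraph with nonnegative integer arc lengths and a set $T$ of vertices, called terminals. Each $\ell\in T$ comes with

* a simple path $P_\ell$ from some vertex $s_\ell$ to $\ell$, and
* a set $F_\ell$ of at most $f$ vertices, disjoint from $P_\ell$.

We require that every walk from $s_\ell$ to $T\setminus\{\ell\}$ of length at most $|P_\ell|$ meets $F_\ell$.

The vertices $s_\ell$ are the *sources*, and the elements of $F_\ell$ are the *faults* of $\ell$. For $v\in P_\ell$, let $r_\ell(v)$ be the length of the part of $P_\ell$ from $v$ to $\ell$. Prepending an initial part of $P_\ell$ to a walk gives the following rule.

> **(★)** If $z\in P_\ell$, then every walk from $z$ to $T\setminus\{\ell\}$ of length at most $r_\ell(z)$ meets $F_\ell$.

In particular, a selector remains a selector if we shrink $T$ or replace paths by suffixes.

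**Lemma 4.** Let $R\in\{1,2,\dots,\infty\}$. Let $H$ be inclusion-minimal among spanning subgraphs that satisfy the preserver condition whenever $\operatorname{dist}_{G-F}(s,v)\le R$. Then $E(H)$ can be partitioned into sets $A_t$, $t\in V$, each of size at most $n$. For each $t$ there is an $f$-selector with $|A_t|$ terminals such that:

1. it has at most $\sigma$ sources, and all its paths have length at most $R$;
2. it has a set $U$ of at most $n$ vertices such that, for every terminal $\ell$ and every positive integer $k$ with $kM\le|P_\ell|$, at least $k$ vertices $u\in U\cap P_\ell$ satisfy $r_\ell(u)\le kM$.

*Proof.* Fix $e\in E(H)$. By minimality, there are a fault set $F$, a source $s$ and a vertex $v$ such that $\operatorname{dist}_{H-F}(s,v)$ is finite, is at most $R$, and increases when $e$ is deleted. Take a shortest $s$–$v$ path in $H-F$. It traverses $e$ towards some endpoint $t\ne s$. Put $e$ in $A_t$. Since $G$ is simple, $|A_t|\le n$.

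Every shortest $s$–$t$ path in $H-F$ ends with $e$. Otherwise one such path would avoid $e$ entirely, and substituting it would give an equally short $s$–$v$ walk without $e$.

Now fix $t$ and build a digraph as follows. Its vertices are $U=V\setminus\{t\}$, together with one vertex $x_g$ for each edge $g$ of $H$ that is in $A_t$ or is not incident with $t$. Whenever such an edge $g$ can be traversed from $a\ne t$ to $a'$, add an arc $a\to x_g$ whose length is the weight of $g$. If $a'\ne t$, also add an arc $x_g\to a'$ of length $0$.

The terminals are the vertices $x_e$ for $e\in A_t$. The path of $x_e$ is the image of the $s$–$t$ path chosen for $e$. Its faults are the vertices representing elements of $F$.

Suppose a walk from $s$ to another terminal $x_{e'}$ avoids these faults and is no longer than this path. Remove its steps of the form $a\to x_g\to a$. The result corresponds to a shortest $s$–$t$ walk in $H-F$ ending with $e'$. Weights in $H$ are positive, so this walk is a path, a contradiction. Thus we have a selector.

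Property 1 is immediate. For property 2, a path of length at least $kM$ in $H$ has at least $k$ edges. The $k$ vertices preceding $t$ are within length $kM$ of its end. ∎

## 3. The length of a selector

Put $K=2(f+2)^2$.

**Theorem 5.** Suppose all paths of an $f$-selector start at the same vertex $s$ and have length at most $R$, where $R\ge0$ is an integer. Then the selector has fewer than $K^{f+2}(R+1)$ terminals.

We will mark longer and longer prefixes of the paths in $f+1$ rounds. If there are too many terminals, each round "exposes" a new fault for almost every terminal. Some terminal then has $f+1$ faults, which is impossible.

### 3.1 A submodular function

A **slot** is a pair $(v,\theta)$, where $v$ is a vertex and $\theta\ge0$ is an integer. Think of it as being at $v$ with $\theta$ units of length left.

A **potential** is a function $p$ from the vertices to the nonnegative integers. Define
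$$
m_p(v)=\begin{cases}0,&v\in T,\\[2pt]
\min\big(\{p(v)\}\cup\{\operatorname{len}(v,w)+p(w):v\to w\text{ is an arc}\}\big),&v\notin T.\end{cases}
$$
The **boundary slots** of $p$ are the slots $(v,\theta)$ with $m_p(v)\le\theta<p(v)$. Their number is
$$\operatorname{cost}(p)=\sum_v\big(p(v)-m_p(v)\big).$$

A potential $p$ **covers** a finite set $Z$ of slots if $p(v)>\theta$ for all $(v,\theta)\in Z$. Define
$$\Phi(Z)=\min\{\operatorname{cost}(p):p\text{ covers }Z\}.$$
Informally, $\Phi(Z)$ is the total delay that must be placed on vertices so that no slot of $Z$ can reach a terminal in time. Clearly $\Phi$ is monotone and $\Phi(\varnothing)=0$.

**Lemma 6.** For finite sets of slots $Z\subseteq Z'$ and $J$,
$$\Phi(Z'\cup J)-\Phi(Z')\le\Phi(Z\cup J)-\Phi(Z).$$

*Proof.* For potentials $p$ and $q$, we have pointwise
$$m_{\min(p,q)}=\min(m_p,m_q),\qquad m_{\max(p,q)}\ge\max(m_p,m_q).$$
Hence $\operatorname{cost}(\min(p,q))+\operatorname{cost}(\max(p,q))\le\operatorname{cost}(p)+\operatorname{cost}(q)$.

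If $p$ covers $Z_1$ and $q$ covers $Z_2$, then their minimum covers $Z_1\cap Z_2$ and their maximum covers $Z_1\cup Z_2$. So
$$\Phi(Z_1\cap Z_2)+\Phi(Z_1\cup Z_2)\le\Phi(Z_1)+\Phi(Z_2).$$
Take $Z_1=Z\cup J$ and $Z_2=Z'$, and use monotonicity. ∎

**Lemma 7.** For every finite set $Z$ of slots, there are slots $(u_i,\theta_i)\in Z$ and pairwise vertex-disjoint simple paths $X_i$ such that $X_i$ goes from $u_i$ to a terminal, $|X_i|\le\theta_i$, and
$$\sum_i\big(\theta_i+1-|X_i|\big)\ge\Phi(Z).$$

*Proof.* Form a circulation network with a node $o$ and two nodes $v^-,v^+$ for each vertex $v$. Give each arc $v^-\to v^+$ capacity $1$ and cost $0$. Add the following arcs of infinite capacity:

* $v^+\to w^-$ of cost $\operatorname{len}(v,w)$, for each arc $v\to w$;
* $\ell^+\to o$ of cost $0$, for each $\ell\in T$;
* $o\to u^-$ of cost $-(\theta+1)$, for each $(u,\theta)\in Z$.

Every cycle uses a unit-capacity arc, so an integral minimum-cost circulation exists. Let its cost be $-\Lambda$.

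Decompose the circulation into simple cycles. They are disjoint except at $o$, and every negative cycle contains $o$. The negative cycles give slots and paths as in the statement, with $\sum_i(\theta_i+1-|X_i|)\ge\Lambda$. It remains to show that $\Phi(Z)\le\Lambda$.

The residual network has no negative cycle. Hence there are integer node prices $\pi$, with $\pi(o)=0$, such that the reduced cost $c(a,a')+\pi(a')-\pi(a)$ is nonnegative on unsaturated arcs and nonpositive on arcs carrying flow. In particular, it is zero on infinite-capacity arcs carrying flow. Summing reduced costs over the circulation gives
$$\Lambda=\sum_v\max\{0,\pi(v^-)-\pi(v^+)\}.$$

Set $p(v)=\max\{0,\pi(v^-)\}$. The arcs leaving $o$ show that $p$ covers $Z$. The other infinite-capacity arcs give $\pi(v^+)\le\operatorname{len}(v,w)+p(w)$ for each arc $v\to w$, and $\pi(\ell^+)\le0$ for each terminal $\ell$.

Consequently, whenever $p(v)>m_p(v)$, we have $p(v)=\pi(v^-)$ and $m_p(v)\ge\pi(v^+)$. Therefore $\operatorname{cost}(p)\le\Lambda$. ∎

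### 3.2 Marking prefixes

A **profile** $a$ assigns to each terminal $\ell$ an integer $a_\ell$ between $0$ and the number of vertices of $P_\ell$. The first $a_\ell$ vertices of $P_\ell$ are *marked for $\ell$*. The terminal is *complete* if its whole path is marked for it.

For $Y\subseteq T$, put
$$Z_a(Y)=\{(v,r_\ell(v)):\ell\in Y,\ v\text{ is marked for }\ell\}.$$
For a set $B$ of incomplete terminals, define $Z_a^+(B)$ in the same way, using the first $a_\ell+1$ vertices of each path.

For $\delta>0$, call $a$ **$\delta$-cheap** if
$$\Phi(Z_a(T))-\Phi(Z_a(Y))\le\delta\,|T\setminus Y|\qquad\text{for all }Y\subseteq T.$$
The zero profile is $\delta$-cheap, and cheapness is preserved when $\delta$ increases. Taking $Y=\varnothing$ shows that a $\delta$-cheap profile satisfies
$$\Phi(Z_a(T))\le\delta|T|.\tag{1}$$

**Lemma 8.** Let $a$ be a coordinatewise maximal $\delta$-cheap profile. Then $\Phi(Z_a^+(B))>\delta|B|$ for every nonempty set $B$ of incomplete terminals.

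*Proof.* Suppose not, and let $B$ be an inclusion-minimal counterexample. Every proper subset $B'$ of $B$ satisfies $\Phi(Z_a^+(B'))\ge\delta|B'|$. Hence
$$\Phi(Z_a^+(B))-\Phi(Z_a^+(B'))\le\delta|B\setminus B'|\qquad\text{for all }B'\subseteq B.\tag{2}$$

Let $a'$ be obtained from $a$ by adding $1$ to the coordinates in $B$. Fix $Y\subseteq T$ and put $Y'=Y\cup B$.

Apply Lemma 6 to $Z_a(Y')\subseteq Z_{a'}(Y')$, with $J=Z_a(T\setminus Y')$. This gives
$$\Phi(Z_{a'}(T))-\Phi(Z_{a'}(Y'))\le\Phi(Z_a(T))-\Phi(Z_a(Y'))\le\delta|T\setminus Y'|.$$
Next apply it to $Z_a^+(B\cap Y)\subseteq Z_{a'}(Y)$, with $J=Z_a^+(B)$. By (2),
$$\Phi(Z_{a'}(Y'))-\Phi(Z_{a'}(Y))\le\Phi(Z_a^+(B))-\Phi(Z_a^+(B\cap Y))\le\delta|B\setminus Y|.$$
Adding the two inequalities shows that $a'$ is $\delta$-cheap. This contradicts maximality. ∎

Define the **clock** of $\ell$ under $a$ by
$$c_a(\ell)=\min\{r_\ell(v):v\text{ is marked for }\ell\},$$
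with $c_a(\ell)=\infty$ if $a_\ell=0$. A fault $v\in F_\ell$ is **exposed for $\ell$ under $a$** if $(v,\theta)\in Z_a(T)$ for some $\theta\ge c_a(\ell)$.

When a profile grows, $Z_a(T)$ grows and no clock increases. So an exposed fault stays exposed.

### 3.3 Proof of Theorem 5

Let $L=|T|$, and put $\delta_j=K^{j-f-2}$ for $0\le j\le f+1$. Suppose for a contradiction that $L\ge K^{f+2}(R+1)$. Equivalently, $R+1\le\delta_0L$.

Let $a^0$ be the zero profile. For $j=0,\dots,f$, choose a maximal $\delta_{j+1}$-cheap profile $a^{j+1}\ge a^j$.

Let $B_j$ be the set of terminals $\ell$ such that

* $\ell$ is incomplete under $a^{j+1}$, and
* exactly the same faults are exposed for $\ell$ under $a^j$ and under $a^{j+1}$.

**Claim.** $|B_j|\le L/(f+2)$ for $j=0,\dots,f$.

The claim implies the theorem. A complete terminal $\ell$ contributes the slot $(\ell,0)$, so it contributes at least $1$ to the cost of any covering potential. By (1), at most $\delta_{f+1}L=L/K$ terminals are complete under $a^{f+1}$. Since
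$$\frac{f+1}{f+2}+\frac1K<1,$$
some terminal is incomplete throughout and belongs to no $B_j$. It gains a newly exposed fault in each of $f+1$ rounds, although it has at most $f$ faults.

*Proof of the claim.* Write $a=a^j$ and $a'=a^{j+1}$. Suppose that $|B_j|>L/(f+2)$.

**Step 1: a potential with few boundary slots.** By (1), some potential of cost at most $\delta_jL$ covers $Z_a(T)$. If its value at $s$ is less than $R+1$, raise that value to $R+1$. No value $m_p(v)$ decreases, so the cost grows by at most $R+1\le\delta_jL$. We obtain a potential $p$ such that
$$p\text{ covers }Z_a(T),\qquad p(s)>R,\qquad\operatorname{cost}(p)\le2\delta_jL.$$

**Step 2: disjoint paths.** Apply Lemma 7 to $Z_{a'}^+(B_j)$, obtaining slots $(u_i,\theta_i)$ and disjoint paths $X_i$. For each $i$, choose a terminal $\ell_i\in B_j$ that contributes this slot. Then $\theta_i=r_{\ell_i}(u_i)$, and all vertices before $u_i$ on $P_{\ell_i}$ are marked for $\ell_i$ under $a'$.

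Put $\gamma_i=\theta_i+1-|X_i|\ge1$. By Lemma 8,
$$\sum_i\gamma_i>\delta_{j+1}|B_j|>\frac{K\delta_jL}{f+2}\ge(f+2)\operatorname{cost}(p).\tag{3}$$

Let $W_i$ be the walk that follows $P_{\ell_i}$ from $s$ to $u_i$ and then follows $X_i$. We divide its positions into two parts. The *head* consists of the positions on $P_{\ell_i}$ strictly before $u_i$. The *tail* consists of the positions on $X_i$.

**Step 3: tokens.** Create a token $(i,k)$ for each $i$ and each $k\in\{0,\dots,\gamma_i-1\}$. Its *time* at a position of $W_i$ is $k$ plus the remaining length of $W_i$. Times do not increase along the walk. Since $k+|X_i|\le r_{\ell_i}(u_i)$, we have:

> **(a)** At each vertex $v$ of the head, and at the first vertex $v=u_i$ of the tail, the token's time is at most $r_{\ell_i}(v)$.

In particular, its time at the first position is at most $R<p(s)$. Place the token at the **last** position of $W_i$ where its time is less than the potential of the vertex. Then:

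> **(b)** At each later position, with vertex $w$, the token's time is at least $p(w)$.

Suppose the token is placed at vertex $z$ with time $\theta$. Then $(z,\theta)$ is a boundary slot. Indeed, $\theta<p(z)$ by the choice of position. If $z\in T$, then $m_p(z)=0\le\theta$. Otherwise the walk has a next vertex $w$, and (b) gives $\theta\ge\operatorname{len}(z,w)+p(w)\ge m_p(z)$.

By (3), some boundary slot $(z,\theta)$ receives at least $f+3$ tokens. At most one of them is placed in a tail, because $z$ lies on at most one $X_i$, and $\theta$ then determines $k$. Each head is simple, so for the same reason it contributes at most one of these tokens.

We therefore have a set $I$ of $f+2$ distinct indices, each with a token placed at $(z,\theta)$ in its head.

**Step 4: finding a fault.** Choose $i\in I$ minimizing $c_{a'}(\ell_i)$, and put $\ell=\ell_i$. The paths $X_{i'}$, $i'\in I$, are disjoint, and $|F_\ell\cup\{\ell\}|\le f+1$. So some $i'\in I$ has $X_{i'}$ disjoint from $F_\ell\cup\{\ell\}$. Put $\ell'=\ell_{i'}$.

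Consider the part of $W_{i'}$ starting at the occurrence of $z$ in its head. It ends at a terminal other than $\ell$. Its length is at most $\theta$, and $\theta\le r_\ell(z)$ by (a) for the token of $i$. By (★), it contains a vertex $v\in F_\ell$.

We have $v\notin X_{i'}$. Also $v\ne z$, because $z\in P_\ell$. Hence $v$ lies in the head of $W_{i'}$, strictly after $z$.

**Step 5: $v$ is exposed for $\ell$ under $a'$.** The vertex $v$ is marked for $\ell'$ under $a'$. Thus $(v,r_{\ell'}(v))\in Z_{a'}(T)$, and
$$r_{\ell'}(v)\ge c_{a'}(\ell')\ge c_{a'}(\ell).$$

**Step 6: $v$ is not exposed for $\ell$ under $a$.** Applying (b) to the token of $i'$ gives $p(v)\le\theta$.

Let $z'$ be the successor of $z$ on $P_\ell$. Applying (a) and (b) to the token of $i$ gives $p(z')\le r_\ell(z')$. Since $p$ covers $Z_a(T)$, the vertex $z'$ is not marked for $\ell$ under $a$. Marked vertices form a prefix, so
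$$c_a(\ell)\ge r_\ell(z)\ge\theta\ge p(v).$$
Every slot $(v,\theta')\in Z_a(T)$ therefore has $\theta'<p(v)\le c_a(\ell)$, as required.

Steps 5 and 6 contradict $\ell\in B_j$. This proves the claim and Theorem 5. ∎

Put $h=2K^{f+2}$.

**Corollary 9.** In any $f$-selector, for every vertex $v$ and every integer $R\ge1$, at most $hR$ terminals $\ell$ satisfy $v\in P_\ell$ and $r_\ell(v)\le R$.

*Proof.* Keep only these terminals, start their paths at $v$, and apply Theorem 5. ∎

## 4. The size of a selector

Put $b=150f^4h$.

**Theorem 10.** Suppose an $f$-selector has at most $\sigma$ sources, has $L\le n$ terminals, and satisfies property 2 of Lemma 4. Then
$$L\le2b\,\sigma^{1/(f+1)}(Mn)^{f/(f+1)}.$$

*Proof.* We may assume $L\ge1$. Define
$$\Delta=M\lceil n/L\rceil,\qquad R_i=(b\Delta)^i\quad(1\le i\le f).$$
Then $Mn/L\le\Delta\le2Mn/L$. It suffices to prove $L<b\sigma R_f$, since this gives $L^{f+1}<b^{f+1}\sigma(2Mn)^f$. Suppose instead that
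$$L\ge b\sigma R_f.\tag{4}$$

The **load** $\lambda(v)$ of a vertex is the number of paths $P_\ell$ containing it. We will find a terminal whose faults have loads in $f+1$ disjoint ranges.

**Step 1: an upper bound on loads at scale $R$.** Fix $R=R_i$, and let
$$Q_\ell=\{v\in P_\ell:r_\ell(v)\le R\}.$$
By Corollary 9, each vertex belongs to at most $hR$ of these sets. Call $\ell$ *good* if

* $|P_\ell|\ge R$, and
* at most $8f^2hR$ terminals $\ell'$ satisfy $F_{\ell'}\cap Q_\ell\ne\varnothing$.

If the first condition fails, then $Q_\ell$ contains a source. By (4), this happens for at most $\sigma hR\le L/(8f)$ terminals.

There are at most $LfhR$ pairs $(\ell,\ell')$ with $F_{\ell'}\cap Q_\ell\ne\varnothing$. So the second condition also fails for at most $L/(8f)$ terminals.

We claim that
$$\lambda(v)\le9f^2hR\qquad\text{whenever }\ell\text{ is good and }v\in Q_\ell.\tag{5}$$
At most $hR$ paths $P_{\ell'}$ through $v$ have $r_{\ell'}(v)\le R$. Every other path $P_{\ell'}$ through $v$ has $r_{\ell'}(v)>R\ge r_\ell(v)$. By (★), $F_{\ell'}$ then meets the suffix of $P_\ell$ starting at $v$, which lies in $Q_\ell$. Since $\ell$ is good, there are at most $8f^2hR$ such terminals $\ell'$. This proves (5).

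**Step 2: most terminals have a fault at scale $R$.** For each $u\in U$, list the good terminals $\ell$ with $u\in Q_\ell$ in nondecreasing order of $r_\ell(u)$. Since $R$ is a multiple of $M$, property 2 puts every good terminal on at least $R/M$ lists.

Let $q=R/(8f\Delta)$, so $q\ge2$. The number of good terminals that have position at most $q$ on all their lists is at most
$$\frac{nq}{R/M}=\frac{Mn}{8f\Delta}\le\frac L{8f}.$$

Any other good terminal $\ell$ has at least $q/2$ predecessors on the list of some vertex $u$. Each predecessor $\ell'$ satisfies $r_{\ell'}(u)\le r_\ell(u)$, so $F_\ell$ meets $Q_{\ell'}$ by (★). Hence some $v\in F_\ell$ belongs to $Q_{\ell'}$ for at least $q/(2f)$ good terminals $\ell'$. This bounds $\lambda(v)$ from below, and (5) bounds it from above.

Thus, for each $i\in\{1,\dots,f\}$, all but at most $3L/(8f)$ terminals have a fault whose load lies in
$$I_i=\left[\frac{R_i}{16f^2\Delta},\ 9f^2hR_i\right].$$
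These intervals are pairwise disjoint, because $R_{i+1}=b\Delta R_i$ and $b>144f^4h$.

**Step 3: most terminals have a fault of still larger load.** For each source, list the terminals whose paths start there, in nondecreasing order of path length. At most $L/4$ terminals have position at most $L/(4\sigma)$.

By (4), $L/(4\sigma)\ge2$. So every other terminal $\ell$ has at least $L/(8\sigma)$ predecessors, and $F_\ell$ meets the path of each of them. Some fault of $\ell$ therefore has load at least
$$\frac{L}{8f\sigma}\ge\frac{bR_f}{8f}>9f^2hR_f.$$
This load lies above all the intervals $I_i$.

Steps 2 and 3 together exclude at most $f\cdot3L/(8f)+L/4<L$ terminals. Any remaining terminal has $f+1$ faults with distinct loads, a contradiction. ∎

## 5. Proofs of the main results

### The upper bounds in Theorems 1 and 2

For Theorem 1, apply Lemma 4 with $R=\infty$, bound each $|A_t|$ by Theorem 10, and sum over $t$. We may take
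$$C_f=2b=600f^4\big(2(f+2)^2\big)^{f+2}.$$

For Theorem 2, take a minimal $H$ for the given $R$ and apply Lemma 4. Applying Corollary 9 at each source gives $|A_t|\le\sigma hR$. Hence $|E(H)|\le h\sigma Rn$. ∎

### The lower bound in Theorem 1

For $M=1$ the lower bound is due to Parter [9]. We give the construction with weights, by nesting the path gadget of Section 1.

**A tree.** Fix an integer $d\ge1$. Let $\mathcal T_0$ be a single vertex, which is both root and leaf. To build $\mathcal T_i$, put $g_i=(2d)^{i-1}$ and take a *spine* $y_1,\dots,y_d$ with unit-weight edges, rooted at $y_1$. Join each $y_j$ to the root of its own copy of $\mathcal T_{i-1}$ by a *leg* of length $2(d-j+1)g_i$. A leg of length $x$ is a path of $\lceil x/M\rceil$ edges with integer weights in $[1,M]$.

Order the $d^i$ leaves lexicographically by their spine indices. We claim that their depths strictly decrease in this order, and that any two depths differ by less than $g_{i+1}$.

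This is trivial for $i=0$. In $\mathcal T_i$, the depths of the roots of consecutive copies decrease by $2g_i-1\ge g_i$. By induction, depths within one copy differ by less than $g_i$. So the order is strictly decreasing, and the total spread is less than $2(d-1)g_i+g_i<g_{i+1}$.

The tree $\mathcal T_f$ has $d^{f-i+1}$ legs at level $i$, each of length at most $(2d)^i$. With $\alpha=2^{f+1}$, its number of vertices is therefore at most
$$1+\sum_{i=1}^f d^{f-i+1}\left(\frac{(2d)^i}{M}+2\right)\le\alpha\left(\frac{d^{f+1}}M+d^f\right).$$

**Selecting a leaf.** Fix a leaf $\ell$. At each of the $f$ levels, its root path leaves a spine at some $y_j$. If $j<d$, fail the edge $y_jy_{j+1}$, or the vertex $y_{j+1}$ in the vertex-failure model. All later leaves are now cut off from the root in the tree, so $\ell$ is the unique nearest leaf.

**The graph.** Suppose $\sigma\le n/(4\alpha)$, and set
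$$d=\left\lfloor\min\left\{\Big(\frac{Mn}{4\alpha\sigma}\Big)^{1/(f+1)},\ \Big(\frac n{4\alpha\sigma}\Big)^{1/f}\right\}\right\rfloor\ge1.$$
Take $\sigma$ disjoint copies of $\mathcal T_f$, with their roots as the sources. They use at most $n/2$ vertices. Join every leaf to each of the remaining vertices by a unit-weight edge.

After selecting $\ell$, the unique shortest path from its source to any remaining vertex $x$ ends with the edge $\ell x$. Every preserver therefore has at least
$$\frac{\sigma d^fn}{2}=\Omega_f\Big(\min\big\{\sigma^{1/(f+1)}M^{f/(f+1)}n^{2-1/(f+1)},\ n^2\big\}\Big)$$
edges. For a directed example, orient the trees away from their roots and the added edges away from the leaves.

If $\sigma>n/(4\alpha)$, use the complete graph with unit weights. All $\Omega_f(n^2)$ edges leaving the sources are needed. ∎

### Proof of Corollary 3

We use the standard reduction from [8, 2]. Call a vertex *heavy* if its degree is at least $\tau$. Random sampling gives a set $S$ of size $O(fn\log n/\tau)$ that contains at least $f+1$ neighbors of every heavy vertex. Let $H$ consist of all edges incident with non-heavy vertices, together with an $S\times V$ preserver from Theorem 1.

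Consider a shortest $x$–$y$ path in $G-F$. If it has no heavy vertex, it lies in $H$. Otherwise, let $v$ be a heavy vertex on it. Each failure destroys at most one of the edges from $v$ to $S$, so $v$ has a neighbor $s\in S$ in $G-F$. Then
$$\operatorname{dist}_{H-F}(x,y)\le\operatorname{dist}_{G-F}(x,s)+\operatorname{dist}_{G-F}(s,y)\le\operatorname{dist}_{G-F}(x,y)+2.$$

The size of $H$ is $O_f\big(n\tau+n^2(\log n/\tau)^{1/(f+1)}\big)$. Taking $\tau=n^{(f+1)/(f+2)}\log^{1/(f+2)}n$ gives the stated bound. ∎

## References

1. S. Baswana, K. Choudhary, L. Roditty. Fault tolerant subgraph for single source reachability: generic and optimal. STOC 2016.
2. G. Bodwin, F. Grandoni, M. Parter, V. Vassilevska Williams. Preserving distances in very faulty graphs. ICALP 2017. arXiv:1703.10293.
3. G. Bodwin, M. Parter. Restorable shortest path tiebreaking for edge-faulty graphs. PODC 2021. arXiv:2102.10174.
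4. G. Bodwin, V. Vassilevska Williams. Better distance preservers and additive spanners. SODA 2016.
5. M. Gupta, S. Khan. Multiple source dual fault tolerant BFS trees. ICALP 2017. arXiv:1704.06907.
6. M. Henzinger, A. Lincoln, S. Neumann, V. Vassilevska Williams. Conditional hardness for sensitivity problems. ITCS 2017. arXiv:1703.01638.
7. D. Marx. Parameterized graph separation problems. Theoretical Computer Science 351(3), 2006.
8. M. Parter. Vertex fault tolerant additive spanners. DISC 2014.
9. M. Parter. Dual failure resilient BFS structure. PODC 2015. arXiv:1505.00692.
10. M. Parter, D. Peleg. Sparse fault-tolerant BFS trees. ESA 2013. arXiv:1302.5401.
11. M. Parter, A. Petruschka. Color fault-tolerant distance preservers: Õptimal size in conditionally Õptimal time. ICALP 2026. arXiv:2504.17868.
12. V. Vassilevska Williams, R. Williams. Subcubic equivalences between path, matrix and triangle problems. FOCS 2010.
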